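\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Sets without odd power differences]{Sets of integers without odd power differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge 3$ be odd. We show that a subset of $\{1,\ldots,N\}$ in which no two elements differ by a positive $k$-th power has $O(N^{1-1/(34k^2)})$ elements. The saving in the exponent is larger, by a factor of order $k$, than that within reach of known bounds for classical Weyl sums. We obtain the same saving in the van der Corput property of the $k$-th powers, and apply it to simultaneous Diophantine approximation.
\end{abstract}
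\maketitle

\section{Introduction}
A set of integers of positive density contains two elements that differ by a positive $k$-th power. This theorem of Furstenberg \cite{F77} and S\'ark\"ozy \cite{S78} has long served as a test for Fourier analytic methods in combinatorics. Let $D_k(N)$ denote the size of the largest subset of $\{1,\ldots,N\}$ having no difference of the form $n^k$ with $n\in\mathbb N$. Upper bounds for $D_k(N)$ were sharpened by Balog, Pelik\'an, Pintz and Szemer\'edi \cite{BPPS}. Later advances for squares, due to Bloom and Maynard \cite{BM} and to Green and Sawhney \cite{GS}, were extended to higher degrees in \cite{Ar} and \cite{Ad}. Two recent preprints of OpenAI \cite{O1,O2} give the estimate
\[
D_k(N)\ll N^{1-c_k}
\]
for some positive number $c_k$. Our concern is the rate at which $c_k$ decays as $k$ grows.

The greedy algorithm shows that $c_k$ cannot exceed $1/k$. On the minor arcs, however, a classical Weyl sum of length $X=N^{1/k}$ is only known to save a power of $X$ with exponent of order $k^{-2}$, even after the proof of the main conjecture in Vinogradov's mean value theorem \cite{BDG}. Arguments that rest on this saving are confined to values of $c_k$ of order $k^{-3}$, and we know of no earlier result that goes further. For odd powers, we gain a factor of order $k$.

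\begin{theorem}\label{thm1.1}
Let $k\ge 3$ be odd. Then one has
\[
D_k(N)\ll_k N^{1-1/(34k^2)}.
\]
\end{theorem}

This is a consequence of a result on trigonometric polynomials. Let $\gamma_k(N)$ be the infimum of the constant terms $a_0$ of the cosine polynomials
\begin{equation}\label{1.1}
T(\alpha)=a_0+\sum_{1\le n\le N^{1/k}}a_n\cos(2\pi n^k\alpha),
\end{equation}
with real coefficients, for which $T(0)=1$ and $T(\alpha)\ge 0$ for all real $\alpha$. The assertion that $\gamma_k(N)\to 0$ is the van der Corput property of the $k$-th powers, established by Kamae and Mend\`es France \cite{KM}. Ruzsa and Montgomery raised the problem of quantifying such statements (see \cite{M94}). For odd $k$, Nin\v{c}evi\'c and Slijep\v{c}evi\'c \cite{NS} obtained a logarithmic saving. Recent work on this property for squares and for cubes may be found in \cite{FL} and \cite{FLMMR}, respectively.

\begin{theorem}\label{thm1.2}
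Let $k\ge 3$ be odd. Then one has $\gamma_k(N)\ll_k N^{-1/(34k^2)}$.
\end{theorem}

Theorem \ref{thm1.1} has a consequence for the fractional parts of monomials. We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer.

\begin{theorem}\label{thm1.3}
Let $k\ge 3$ be odd. There is a number $C=C(k)$ with the following property. Suppose that $X\ge 1$, that $\alpha_1,\ldots,\alpha_l\in\mathbb R$, and that $\eta_1,\ldots,\eta_l\in(0,1]$ satisfy
\[
\eta_1\cdots\eta_l\ge CX^{-1/(34k)}.
\]
Then there is a natural number $n\le X$ with $\|\alpha_in^k\|<\eta_i$ $(1\le i\le l)$.
\end{theorem}

In particular, one may arrange that $\|\alpha_in^k\|\ll_k X^{-1/(34kl)}$ for each $i$. For general polynomials of degree $k$ without constant term, Maynard \cite{Ma} obtained an exponent proportional to $1/l$, and Lau \cite{La} one of order $1/(k^2l)$. When $l=1$, Br\"udern and Wooley \cite{BW} obtained an exponent asymptotic to $1/(k\log k)$, and Davidson \cite{Da} has replaced this by $1/(12.04k)$ for large $k$. The deduction of Theorem \ref{thm1.3} in \S6 shows that any improvement in the order of the exponent in Theorem \ref{thm1.1} would improve the order of this last exponent as well.

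We should be clear about what is not proved. We make no claim for even $k$, because our argument needs the Gauss sums to be real. We do not determine the best exponent, the order of which is now confined between $k^{-2}$ and $k^{-1}$ for odd $k$. Our interest is in large $k$, and the constant $34$ is not meant to be competitive for small exponents.

The polynomial \eqref{1.1} is built from integers $n=my$ in which the two factors have separate tasks. The variable $y$ carries a signed weight that makes the major arc approximation almost non-negative. The use of a truncated Ramanujan expansion and a Fej\'er kernel for this purpose follows the pattern of Green's work \cite{Gr} on shifted primes, and positive combinations of cubic Gauss sums occur in work of Matolcsi and Ruzsa \cite{MR}. This positivity survives the substitution of $\alpha m^k$ for $\alpha$. We may therefore average $m$ over any dense set, knowing nothing of its distribution in residue classes. We choose a set of well-factorable integers whose $k$-th powers satisfy a strong mean value estimate of order $O(k)$. Such sets were found by Chow and Dietmann \cite{CD}, and our numerical constant depends on a refinement of their work by Davidson \cite{Da}.

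Two further points need care if the factor $k$ is to be retained. First, Gauss sums to small prime moduli need not exhibit useful cancellation. We deal with this by truncating the Ramanujan expansion according to the size of its coefficients, rather than the size of its moduli. Second, the weight involves divisors $d$ for which $\alpha d^k$ may lie on a major arc although $\alpha$ does not. We therefore prove in \S3 a single approximation that is valid on major and minor arcs alike.

\section{Mean value estimates}
From now on, the odd number $k\ge 3$ is fixed. We put $e(z)=\mathrm e^{2\pi\mathrm iz}$, reserve the letter $p$ for primes, and write $\tau(q)$ and $\omega(q)$ for the number of divisors and of distinct prime divisors of $q$. Statements involving $\varepsilon$ are claimed for every $\varepsilon>0$, and the value of $\varepsilon$ may change from line to line. Implicit constants may depend on $k$, on $\varepsilon$, and on the pair $(t,\Delta)$ that we now introduce.

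Let $t$ be an even natural number, and let $0\le\Delta<1$. We call the pair $(t,\Delta)$ \emph{admissible} when, for each large real number $P$, there is a set $\mathscr B\subseteq[1,P]\cap\mathbb Z$ such that the exponential sum
\[
f(\alpha)=\sum_{m\in\mathscr B}e(\alpha m^k)
\]
satisfies
\begin{equation}\label{2.1}
f(0)=|\mathscr B|\gg P\quad\text{and}\quad \int_0^1|f(\alpha)|^t\d\alpha\ll P^{t-k+\Delta}.
\end{equation}
No other property of $\mathscr B$ will be used. The following lemma collects what we need from the literature.

\begin{lemma}\label{lem2.1}
The following pairs are admissible.
\begin{enumerate}
\item[(a)] The pair $(2^k,1/100)$.
\item[(b)] When $k\ge 7$, the pair $(t,k\mathrm e^{1-t/k})$, for each even $t>k(1+\log k)$.
\item[(c)] The pair $(t,4/k^2)$, for some even $t\le C_0k$, where $C_0$ is an absolute constant.
\item[(d)] When $k\ge 21$, the pair $(t,0)$, for some even $t<6.873k$.
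\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Hua's lemma \cite[Lemma 2.5]{V97}, with $\mathscr B=[1,P]\cap\mathbb Z$.

For (b), let $\mathscr B$ consist of the integers up to $P$ with no prime factor exceeding $P^\eta$, so that $|\mathscr B|\gg_\eta P$. Define $\delta>0$ by $\delta+\log\delta=1-t/k$. A theorem of Wooley \cite[Theorem 2.1]{W93} (see also \cite[Theorem 2.1]{BW}) bounds the integral in \eqref{2.1} by $O(P^{t-k+k\delta+\varepsilon})$ when $\eta$ is small enough in terms of $\varepsilon$. Since $\delta<\mathrm e^{1-t/k}$, part (b) follows.

Chow and Dietmann \cite[Theorem 1.2]{CD} establish \eqref{2.1} with $\Delta=4/k^2$ and an integer $t=O(k)$. The trivial bound $|f(\alpha)|\le P$ allows $t$ to be increased by one if it is odd, and this gives (c).

Finally, part (d) is the sharp moment estimate proved in \cite[\S6]{Da}. The set $\mathscr B$ is the set of marked roots of \cite[\S2]{Da}, and the bound for the order of the moment is obtained in \cite[\S5]{Da}.
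\end{proof}

\section{A uniform approximation to a bilinear sum}
We fix an admissible pair $(t,\Delta)$, a large number $P$, and a set $\mathscr B$ satisfying \eqref{2.1}. When $x$ is rational, and $q\in\mathbb N$ satisfies $qx\in\mathbb Z$, put
\[
G(x)=\frac1q\sum_{y=1}^qe(xy^k).
\]
This does not depend on the choice of $q$. Since $k$ is odd, the substitution $y\mapsto -y$ shows that $G(x)$ is real. By \cite[Theorem 4.2]{V97}, one has
\begin{equation}\label{3.1}
G(a/q)\ll q^{-1/k}\quad\text{when $(a,q)=1$.}
\end{equation}
Next, write $w(u)=2ku^{k-1}(1-u^k)$ and
\[
J(\beta)=\int_0^1w(u)e(\beta u^k)\d u=2\int_0^1(1-v)e(\beta v)\d v.
\]
Then $J(0)=1$, and
\begin{equation}\label{3.2}
\operatorname{Re}J(\beta)=\Bigl(\frac{\sin\pi\beta}{\pi\beta}\Bigr)^2\in[0,1],\qquad J(\beta)\ll(1+|\beta|)^{-1}.
\end{equation}

The object of this section is the sum
\[
g(\theta;Z)=\frac1{Z|\mathscr B|}\sum_{1\le z\le Z}w(z/Z)f(\theta z^k).
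\]
Throughout the section we suppose that $1\le Z\le P$ and $W\ge 1$, and that $\theta=b/s+\xi$, where $b\in\mathbb Z$ and $s\in\mathbb N$ satisfy
\begin{equation}\label{3.3}
(b,s)=1,\qquad s\le 2P^k,\qquad s|\xi|\le\tfrac12Z^{-k}.
\end{equation}
We put
\[
U=|\xi|(PZ)^k\quad\text{and}\quad\Theta=s(1+U).
\]

Our first lemma is useful when $\Theta$ is large. Its proof is a version of Vinogradov's large sieve argument, as developed in \cite[\S10]{V89}, \cite[\S4]{W95} and \cite[Lemma 3.1]{BW}. As in the last of these, we apply the Sobolev--Gallagher inequality directly.

\begin{lemma}\label{lem3.1}
One has
\[
g(\theta;Z)\ll P^\varepsilon W^{-1}+P^\varepsilon\Bigl(P^\Delta\bigl(Z^{-1}+W^{k-1}\Theta^{-1}\bigr)\Bigr)^{1/t}.
\]
\end{lemma}

\begin{proof}
Let $\mathscr Z$ be the set of natural numbers $z\le Z$ with $z/(z,s)>Z/W$. At most $\tau(s)Z/W$ natural numbers $z\le Z$ lie outside $\mathscr Z$, and so
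\begin{equation}\label{3.4}
g(\theta;Z)\ll P^\varepsilon W^{-1}+(PZ)^{-1}\sum_{z\in\mathscr Z}|f(\theta z^k)|.
\end{equation}

Let $I$ be an arc of $\mathbb R/\mathbb Z$ of length at most $P^{-k}$. We claim that
\begin{equation}\label{3.5}
\#\{z\in\mathscr Z:\theta z^k\in I\}\ll P^\varepsilon(1+ZW^{k-1}\Theta^{-1}).
\end{equation}
By \eqref{3.3}, one has $|\xi z^k|\le 1/(2s)$ and $P^{-k}\le 2/s$. Hence the integers $z$ counted in \eqref{3.5} give rise to at most four values of $z^k$ modulo $s$. There are $\tau(s)$ possible values of $h=(z,s)$. It therefore suffices to count those $z$ for which $h$, and the residue of $z^k$ modulo $s$, are both prescribed.

Let $hy_1$ and $hy_2$ be two such integers. Then $Z/W<y_i\le Z/h$, so that $h<W$ and
\[
h^k|y_1-y_2|\le ZW^{k-1}.
\]
The number $\xi h^k(y_1^k-y_2^k)$ lies within $P^{-k}$ of an integer, and has absolute value at most $1/2$. Its absolute value is thus at most $P^{-k}$, whence
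\[
|\xi|h^k(Z/W)^{k-1}|y_1-y_2|\le P^{-k}.
\]
These two inequalities combine to give
\begin{equation}\label{3.6}
|y_1-y_2|\le 2ZW^{k-1}h^{-k}(1+U)^{-1}.
\end{equation}
Now put $s'=s/(s,h^k)$. Then $y_1^k\equiv y_2^k\pmod{s'}$. Moreover, since $s'$ divides $s/h$ and $(y_i,s/h)=1$, one has $(y_i,s')=1$. The congruence $y^k\equiv 1\pmod{s'}$ has $O(s^\varepsilon)$ solutions, and so, once $y_1$ is fixed, the integer $y_2$ lies in one of $O(s^\varepsilon)$ residue classes modulo $s'$. As $s'\ge sh^{-k}$, the claim \eqref{3.5} follows from \eqref{3.6}.

Divide $\mathbb R/\mathbb Z$ into $\lceil P^k\rceil$ arcs $I$ of equal length, and put $F=f^{t/2}$. This is a trigonometric polynomial of degree at most $tP^k/2$. By the Sobolev--Gallagher inequality \cite[Lemma 1.1]{M71}, followed by Schwarz's inequality and Parseval's identity, one has
\begin{align*}
\sum_I\sup_{\alpha\in I}|F(\alpha)|^2&\ll P^k\int_0^1|F(\alpha)|^2\d\alpha+\int_0^1|F(\alpha)F'(\alpha)|\d\alpha\\
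&\ll P^k\int_0^1|f(\alpha)|^t\d\alpha.
\end{align*}
We deduce from \eqref{2.1} and \eqref{3.5} that
\[
\sum_{z\in\mathscr Z}|f(\theta z^k)|^t\ll P^{t+\Delta+\varepsilon}(1+ZW^{k-1}\Theta^{-1}).
\]
The lemma follows on applying H\"older's inequality in \eqref{3.4}.
\end{proof}

We now compare $g(\theta;Z)$ with its major arc approximation, leaving the average over $\mathscr B$ unevaluated. There is no restriction on the size of $\Theta$.

\begin{lemma}\label{lem3.2}
Suppose that \eqref{3.3} holds, and that $W^{t+k}P^\Delta\le Z\le P$. Then
\begin{equation}\label{3.7}
g(\theta;Z)=\frac1{|\mathscr B|}\sum_{m\in\mathscr B}G(bm^k/s)J\bigl(\xi(mZ)^k\bigr)+O(P^\varepsilon W^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\Theta\le Z/W$. For each $m\in\mathscr B$ and $x\ge 0$, periodicity gives
\[
\sum_{1\le z\le x}e(bm^kz^k/s)=xG(bm^k/s)+O(s).
\]
The function $x\mapsto w(x/Z)e(\xi m^kx^k)$ vanishes at $x=Z$, and has total variation $O(1+U)$ on $[0,Z]$. Hence, by partial summation,
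\[
\frac1Z\sum_{1\le z\le Z}w(z/Z)e(\theta m^kz^k)=G(bm^k/s)J\bigl(\xi(mZ)^k\bigr)+O(\Theta/Z).
\]
On averaging over $m$, we obtain \eqref{3.7}.

Suppose next that $\Theta>Z/W$. We show that both $g(\theta;Z)$ and the main term in \eqref{3.7} are absorbed by the error term. Lemma \ref{lem3.1} and the hypothesis on $Z$ yield
\[
g(\theta;Z)\ll P^\varepsilon W^{-1}+P^\varepsilon(P^\Delta W^kZ^{-1})^{1/t}\ll P^\varepsilon W^{-1}.
\]
The denominator of $bm^k/s$ in lowest terms is at least $s/(s,m)^k$. Also, when $m\le P$, one has $1+|\xi|(mZ)^k\ge(m/P)^k(1+U)$. Thus, by \eqref{3.1} and \eqref{3.2},
\[
G(bm^k/s)J\bigl(\xi(mZ)^k\bigr)\ll\frac{(s,m)}{s^{1/k}}\bigl(1+|\xi|(mZ)^k\bigr)^{-1/k}\le\frac{(s,m)P}{m\Theta^{1/k}}.
\]
Since $|\mathscr B|\gg P$, the main term in \eqref{3.7} is
\[
\ll\Theta^{-1/k}\sum_{m\le P}\frac{(s,m)}m\ll\Theta^{-1/k}\tau(s)\log P.
\]
This is $O(P^\varepsilon W^{-1})$, because $\Theta>Z/W\ge W^k$.
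\end{proof}

\section{Positive combinations of Gauss sums}
We next construct the signed weight. Put
\begin{equation}\label{4.1}
L=\frac{\log(4k^2)}{\log 2},
\end{equation}
and let $\kappa$ be the completely multiplicative function with
\[
\kappa(p)=\min\{\tfrac12,kp^{-1/2}\}.
\]
When $r\in\mathbb N$ and $x\in\mathbb Q$, define
\[
E_r(x)=\sum_{d|r}\mu(r/d)G(d^kx).
\]
This is the mean value of $e(xy^k)$ against the Ramanujan sum $c_r(y)$.

\begin{lemma}\label{lem4.1}
Suppose that $q\in\mathbb N$ and $qx\in\mathbb Z$. Then $E_r(x)=0$ unless $r|q$, and
\[
\sum_{r|q}\kappa(r)E_r(x)\ge 0.
\]
\end{lemma}

\begin{proof}
Write $x\equiv\sum_px_p\pmod 1$, where the denominator of $x_p$ is a power of $p$ dividing $q$, and $x_p=0$ when $p\nmid q$. The value of $G(d^kx_p)$ depends only on the power of $p$ dividing $d$. By the Chinese remainder theorem, one has $G(d^kx)=\prod_pG(d^kx_p)$. Hence, when $r=\prod_pp^{j_p}$, one has
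\[
E_r(x)=\prod_pE_{p^{j_p}}(x_p).
\]
Fix a prime $p$, and abbreviate $G(p^{jk}x_p)$ to $G_j$, and $\kappa(p)$ to $\kappa$. Then $E_1(x_p)=G_0$, and $E_{p^j}(x_p)=G_j-G_{j-1}$ for $j\ge 1$. If $p^j\nmid q$, then $G_j=G_{j-1}=1$, and this proves the first assertion. It follows also that the sum in the lemma is the product, over the primes $p$, of the factors
\[
\sigma_p=\sum_{j\ge 0}\kappa^jE_{p^j}(x_p)=(1-\kappa)\sum_{j\ge 0}\kappa^jG_j.
\]

We show that each $\sigma_p$ is positive. If $x_p$ is an integer, then $\sigma_p=1$. Otherwise, write the denominator of $x_p$ as $p^{uk+v}$, with $u\ge 0$ and $1\le v\le k$. Then $G_j=1$ for $j>u$, and \cite[Lemma 4.4]{V97} shows that $G_j=p^{j-u}G_u$ for $0\le j\le u$. Thus
\begin{equation}\label{4.2}
\sigma_p=\kappa^{u+1}+(1-\kappa)G_u\sum_{j=0}^u\kappa^jp^{j-u}.
\end{equation}

We claim that the real number $G_u$ satisfies
\begin{equation}\label{4.3}
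(1-\kappa)G_u\ge p^{-1}-\kappa.
\end{equation}
The argument of this Gauss sum has denominator $p^v$, and so each of its terms with $p|y$ is equal to $1$. Hence $G_u\ge -1+2/p$. This gives \eqref{4.3} when $p\le 4k^2$, for then $\kappa=1/2$. When $p>4k^2$, one has $p\nmid k$. By \cite[Lemmata 4.3 and 4.4]{V97}, one then has $|G_u|\le(k-1)p^{-1/2}$ if $v=1$, and $G_u=1/p$ if $v\ge 2$. In either case,
\[
(1-\kappa)G_u\ge-(k-1)p^{-1/2}=p^{-1/2}-\kappa,
\]
and \eqref{4.3} again holds. On substituting \eqref{4.3} into \eqref{4.2}, we conclude that
\[
\sigma_p\ge\kappa^{u+1}-(\kappa-p^{-1})\sum_{j=0}^u\kappa^jp^{j-u}=p^{-u-1}>0.\qedhere
\]
\end{proof}

The truncation is carried out in the next lemma. The support of the resulting weights extends to a power of $V$ that grows with $k$, but the exponent in the bound for their total mass does not grow.

\begin{lemma}\label{lem4.2}
For each $V\ge 1$, there are real numbers $\lambda_d$ $(1\le d\le V^L)$ with
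\begin{equation}\label{4.4}
\sum_d\lambda_d=1\quad\text{and}\quad\sum_d|\lambda_d|\ll V^{1+\varepsilon},
\end{equation}
and such that, whenever $q\in\mathbb N$ and $qx\in\mathbb Z$, one has
\begin{equation}\label{4.5}
\sum_d\lambda_dG(d^kx)\ge-\tau(q)^2V^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathscr R$ be the set of natural numbers $r$ with $\kappa(r)\ge 1/V$. By \eqref{4.1}, one has
\[
\kappa(p)=\tfrac12\min\{1,(4k^2/p)^{1/2}\}\le\tfrac12(4k^2/p)^{1/L}=p^{-1/L}.
\]
Hence $r\le V^L$ for all $r\in\mathscr R$. We put
\[
\lambda_d=\sum_{\substack{r\in\mathscr R\\ d|r}}\mu(r/d)\kappa(r).
\]
Since $1\in\mathscr R$, the sum of the numbers $\lambda_d$ is $\kappa(1)=1$. Moreover,
\[
\sum_d|\lambda_d|\le\sum_{r\in\mathscr R}2^{\omega(r)}\kappa(r)\le V^{1+\varepsilon}\sum_{r=1}^\infty 2^{\omega(r)}\kappa(r)^{2+\varepsilon}
\le V^{1+\varepsilon}\prod_p\bigl(1+4\kappa(p)^{2+\varepsilon}\bigr).
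\]
The product converges, and this confirms \eqref{4.4}.

Finally, Lemma \ref{lem4.1} shows that
\[
\sum_d\lambda_dG(d^kx)=\sum_{\substack{r\in\mathscr R\\ r|q}}\kappa(r)E_r(x)\ge-\sum_{\substack{r\notin\mathscr R\\ r|q}}\kappa(r)|E_r(x)|.
\]
In the last sum one has $\kappa(r)<1/V$ and $|E_r(x)|\le\tau(q)$, and \eqref{4.5} follows.
\end{proof}

\section{The proof of Theorem \ref{thm1.2}}
We first bound $\gamma_k(N)$ in terms of an arbitrary admissible pair.

\begin{theorem}\label{thm5.1}
Let $(t,\Delta)$ be admissible, define $L$ by \eqref{4.1}, and put
\[
\rho=\frac{1-\Delta}{2k(2t+2k+L)}.
\]
Then one has $\gamma_k(N)\ll N^{\varepsilon-\rho}$.
\end{theorem}

\begin{proof}
Since $\gamma_k(N)\le 1$, we may suppose that $N$ is large. Put
\[
P=N^{1/(2k)},\qquad V=N^\rho,\qquad W=V^2,
\]
so that $P=V^LW^{t+k}P^\Delta$. With the weights of Lemma \ref{lem4.2}, define
\[
H(\alpha)=\operatorname{Re}\sum_{d\le V^L}\lambda_d\,g(\alpha d^k;P/d).
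\]
This is a real linear combination of the functions $\cos(2\pi n^k\alpha)$, in which $n=dzm$ satisfies $1\le n\le P^2=N^{1/k}$.

Let $\alpha\in\mathbb R$. By Dirichlet's theorem, we may write $\alpha=a/q+\beta$, with $a\in\mathbb Z$, $1\le q\le 2P^k$ and $q|\beta|\le\tfrac12P^{-k}$. Given $d\le V^L$, let $b/s$ be the fraction $ad^k/q$ in lowest terms, and put $\xi=\beta d^k$ and $Z=P/d$. Then $s\le q$ and $\xi Z^k=\beta P^k$, so that \eqref{3.3} holds. Also, one has $W^{t+k}P^\Delta\le Z\le P$. Lemma \ref{lem3.2} therefore gives
\[
g(\alpha d^k;P/d)=\frac1{|\mathscr B|}\sum_{m\in\mathscr B}G(d^kam^k/q)J\bigl(\beta(mP)^k\bigr)+O(P^\varepsilon V^{-2}).
\]
Here the argument of $J$ does not depend on $d$, and the Gauss sums are real. On summing over $d$ and applying \eqref{4.4}, we obtain
\begin{equation}\label{5.1}
H(\alpha)=\frac1{|\mathscr B|}\sum_{m\in\mathscr B}\operatorname{Re}J\bigl(\beta(mP)^k\bigr)\sum_{d\le V^L}\lambda_dG(d^kam^k/q)+O(N^\varepsilon V^{-1}).
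\end{equation}

We now use \eqref{3.2}, together with \eqref{4.5} for $x=am^k/q$. Since $\tau(q)^2\ll N^\varepsilon$, there is a positive number $K\ll N^{\varepsilon-\rho}$ such that $H(\alpha)\ge-K$ for all real $\alpha$. When $\alpha=0$, we may take $a=0$, $q=1$ and $\beta=0$, and then \eqref{4.4} and \eqref{5.1} show that $H(0)=1+O(N^{\varepsilon-\rho})$. Consequently, the function
\[
T(\alpha)=\frac{K+H(\alpha)}{K+H(0)}
\]
is a non-negative polynomial of the shape \eqref{1.1}, with $T(0)=1$ and $a_0\ll N^{\varepsilon-\rho}$.
\end{proof}

By Lemma \ref{lem2.1}(c), one may take $\rho\ge c/k^2$ in Theorem \ref{thm5.1}, with an absolute constant $c>0$. Thus the order of our exponent depends only on the mean value estimate of \cite{CD}, and not on the numerical work in \cite{Da}. Even Lemma \ref{lem2.1}(b), with $t=k(\log k+\log\log k+O(1))$, gives $\rho^{-1}=(4+o(1))k^2\log k$. It remains to confirm the constant $34$.

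\begin{proof}[The proof of Theorem \ref{thm1.2}]
By Theorem \ref{thm5.1}, it suffices to find an admissible pair with
\begin{equation}\label{5.2}
2t+2k+L<17k(1-\Delta).
\end{equation}
When $k\ge 21$, one has $L<k$. With the pair of Lemma \ref{lem2.1}(d), the left hand side of \eqref{5.2} is then smaller than $16.746k$, while $\Delta=0$.

When $7\le k\le 19$, we use Lemma \ref{lem2.1}(b) with $t=6k$. The inequality \eqref{5.2} becomes $L/k+17\mathrm e^{-5}k<3$. In this range one has $L<10.5$, and also $17\mathrm e^{-5}<0.115$. The convex function $10.5/k+0.115k$ is smaller than $2.74$ at both $k=7$ and $k=19$, and so \eqref{5.2} holds.

Finally, when $k$ is $3$ or $5$, we use Lemma \ref{lem2.1}(a). The left hand side of \eqref{5.2} is smaller than $28$ and $81$, respectively, while the right hand side exceeds $50$ and $84$.
\end{proof}

\section{Difference sets and fractional parts}
The remaining theorems follow by familiar arguments (compare \cite{KM} and \cite[Chapter 2]{M94}).

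\begin{proof}[The proof of Theorem \ref{thm1.1}]
Let $A$ be a non-empty subset of $\{1,\ldots,N\}$ with no difference of the form $n^k$ $(n\in\mathbb N)$, and put $S(\alpha)=\sum_{x\in A}e(\alpha x)$. Let $T$ be a non-negative polynomial of the shape \eqref{1.1} with $T(0)=1$. When $x,y\in A$ and $1\le n^k\le N$, the integers $x-y\pm n^k$ are non-zero, and are smaller than $2N$ in absolute value. By orthogonality modulo $2N$, therefore,
\[
a_0|A|=\frac1{2N}\sum_{j=0}^{2N-1}\Bigl|S\Bigl(\frac j{2N}\Bigr)\Bigr|^2T\Bigl(\frac j{2N}\Bigr)\ge\frac{|A|^2}{2N},
\]
where we have retained only the term $j=0$. Hence $D_k(N)\le 2N\gamma_k(N)$, and the conclusion follows from Theorem \ref{thm1.2}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.3}]
Put $N=\lfloor X^k\rfloor$. For $\boldsymbol\theta\in[0,1)^l$, consider the set of integers $x$ with $1\le x\le N$ for which the fractional part of $\alpha_ix-\theta_i$ is smaller than $\eta_i$ for each $i$. The mean size of this set, as $\boldsymbol\theta$ varies, is $N\eta_1\cdots\eta_l$. One such set therefore has at least $CNX^{-1/(34k)}$ elements. Since $N\ge X^k/2$, Theorem \ref{thm1.1} shows that this number exceeds $D_k(N)$ when $C$ is large enough in terms of $k$. The set then has two elements that differ by $n^k$, for some natural number $n\le X$, and one has $\|\alpha_in^k\|<\eta_i$ for $1\le i\le l$.
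\end{proof}

\end{document}
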